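\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{op}[theorem]{Open Problem}

\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\newcommand{\sU}{\mathscr U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Tensor product decompositions of existentially closed factors]{Tensor product decompositions of existentially closed and infinitely generic II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no existentially closed II$_1$ factor has a full II$_1$ tensor factor, as conjectured by Chifan, Drimbe and Ioana. For every infinitely generic II$_1$ factor $M$ we determine the tensor factors completely: if $M=A\overline{\otimes}B$ with $A$ and $B$ diffuse, then one of them is hyperfinite and the other is isomorphic to $M$. This follows from a dichotomy for arbitrary embeddings $M\to M\overline{\otimes}M$. The dichotomy also shows that $M$ is not a crossed product by a non-amenable group. In particular, $M$ is neither a group factor nor a group measure space factor.
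\end{abstract}

\maketitle

\section{Introduction}

A II$_1$ factor is \emph{prime} if it is not the tensor product of two II$_1$ factors. The first examples were found by Popa \cite{Po83}, and the first separable ones by Ge \cite{Ge98}. Many more have come from Ozawa's solidity theorem \cite{Oz04} and from deformation/rigidity theory. At the other extreme are the \emph{McDuff} factors, which satisfy $M\cong M\ot R$, where $R$ is the hyperfinite II$_1$ factor. For such a factor, the strongest possible indecomposability statement is that $M$ and $R$ are the two factors in every decomposition. Results in this direction are known for McDuff's group factors \cite{Su19}.

Model theory supplies a large class of McDuff factors, the \emph{existentially closed} ones \cite{GHS13,FGHS16}. These are not of the form $R\ot B$ with $B$ full \cite{AGKE22}. Chifan, Drimbe and Ioana introduced a class $\mathcal{ET}$ of existentially closed factors which are inductive limits of certain prime property (T) factors, and proved that its members have no full II$_1$ tensor factor \cite[Theorem 7.1]{CDI22}. They conjectured that this is true of every existentially closed factor $M$, and that $M=A\ot R$ always forces $A\cong M$ \cite[Conjectures 7.5 and 7.10]{CDI22}. They also excluded decompositions $A\ot B$ in which $A$ and $B$ have a common non-amenable subfactor \cite[Theorem 7.7]{CDI22}. As far as we know, decompositions into two non-amenable factors have not been excluded for any existentially closed factor.

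Our first goal is to remove the restriction to $\mathcal{ET}$. Let $M=A\ot B$ be a decomposition of an arbitrary existentially closed factor into II$_1$ factors. We prove in Theorem \ref{nofull} that $B$ is not full, which settles the first conjecture. We prove in Theorem \ref{free} that $B$ is hyperfinite as soon as $A$ contains $L(\mathbb F_2)$. Both proofs are short, and the second relies on a theorem of Ioana and Tan \cite{IT23}.

Our second and main goal is to find all tensor decompositions of the \emph{infinitely generic} factors of \cite{FGHS16}. These form a canonical class of existentially closed factors, and every separable II$_1$ factor embeds into one of them. We show that every infinitely generic factor $M$ has the following properties.
\begin{enumerate}
\item Every embedding $M\to M\ot M$ is the direct sum of a part which is amenable relative to $M\ot1$ and a part which is amenable relative to $1\ot M$ (Theorem \ref{main}).
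\item If $M=A\ot B$ for II$_1$ factors $A$ and $B$, then, up to order, $A\cong M$ and $B\cong R$ (Theorem \ref{tensor}).
\item If $M=Q\rtimes\Gamma$ for a trace preserving action, then $\Gamma$ is amenable. Hence $M$ is neither a group factor nor a group measure space factor (Theorem \ref{crossed}).
\end{enumerate}
Item (2) contains the second conjecture for infinitely generic factors. Item (3) provides existentially closed factors that are not group factors, whose existence was left open in \cite[Section 8]{CDI22}. We do not know whether (1)--(3) hold for all existentially closed factors.

Two recent works are close to (1). Fern\'andez Quero, Ioana and Tan \cite{FIT26} constructed amalgamated free product factors $M$ for which all embeddings $M\to M\ot M$ come from the two canonical ones, and deduced the absence of crossed product decompositions. Like them, we use the separability of the space of embeddings of a property (T) factor to diagonalize over these embeddings. Ma \cite{Ma26a,Ma26b} showed that ultrapowers of II$_1$ factors do not embed into group von Neumann algebras, and that their embeddings into a tensor product intertwine into one leg. Lemma \ref{height} below is a version of \cite[Lemma 3.1]{Ma26b}, and the comparison of tensor rank with the injective norm is also used there. Ma's argument needs all Haar unitaries to be conjugate, which is impossible in a separable II$_1$ factor.

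In our situation $M$ is separable and is given rather than constructed. We are not even given a property (T) subfactor of $M$. We first build an infinitely generic factor $\widetilde M\supset M$ as a union of property (T) factors, each of which obstructs almost multiplicative maps into tensor products (Section \ref{obstruction}). We then encode an embedding $M\to M\ot M$ by two unitaries and some bicommutant relations in an ultrapower of $M$. Since $M$ and $\widetilde M$ have isomorphic ultrapowers, this code can be read in $\widetilde M$, where the obstruction applies (Section \ref{generic}). The indecomposability results are proved in Section \ref{results}, and Section \ref{open} lists the remaining problems.

\section{Preliminaries}

\subsection{Terminology}
Tracial von Neumann algebras are assumed separable, with the exception of ultraproducts. An \emph{extension} of $P$ is a tracial von Neumann algebra containing $P$ unitally and with the same trace. We write $\odot$ for the algebraic tensor product. If $D\subset P$ and $\alpha:D\to P$ is a trace preserving embedding, then $\alpha$ is implemented by a unitary in an extension of $P$, namely the HNN extension \cite{Ue05,FV12}.

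A \emph{Markov map} is a unital, trace preserving, completely positive map. Such a map is normal and $\|\cdot\|_2$-contractive, and its $L^2$-adjoint is again a Markov map. If $\Theta$ is Markov, $\|x\|\le1$ and $u$ is unitary, then
\begin{equation}\label{mult}
\|\Theta(xu)-\Theta(x)\Theta(u)\|_2^2\le 1-\|\Theta(u)\|_2^2 .
\end{equation}
Indeed, in a Stinespring dilation $\Theta=V^*\rho(\cdot)V$ the difference is $d=V^*\rho(x)(1-VV^*)\rho(u)V$, and $d^*d\le1-\Theta(u)^*\Theta(u)$.

The letter $\omega$ denotes a countably incomplete ultrafilter on a set $I$. Thus there are numbers $\eps_i>0$ with $\lim_\omega\eps_i=0$. For a subset or tuple $Y$ in $P^\omega$, we put $Y^c=Y'\cap P^\omega$ and $Y^{cc}=(Y^c)^c$.

\subsection{Intertwining and relative amenability}
Let $A\subset pPp$ and $B\subset P$ be von Neumann subalgebras. By Popa's theorem \cite{Po06}, the following conditions are equivalent, and we write $A\prec_PB$ when they hold.
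\begin{itemize}
\item There is a non-zero projection $f\in A'\cap p\langle P,e_B\rangle p$ of finite canonical trace.
\item No sequence $u_n\in\sU(A)$ satisfies $\|E_B(xu_ny)\|_2\to0$ for all $x,y\in P$.
\end{itemize}
If $A\nprec_PB_1$ and $A\nprec_PB_2$, then a single sequence works for both $B_1$ and $B_2$. To see this, apply the theorem to the diagonal copy of $A$ and to $B_1\oplus B_2$ inside $P\oplus P$.

Following \cite{OP10}, $A$ is \emph{amenable relative to $B$} if $p\langle P,e_B\rangle p$ carries an $A$-central positive functional which restricts to $\tau$ on $pPp$. We allow $p=0$. By \cite{Co76}, a II$_1$ factor $A\subset\mathbb B(\mathcal H)$ is hyperfinite if $\mathbb B(\mathcal H)$ has an $A$-central state. The basic constructions of $Q\ot1$ and $1\ot Q$ in $Q\ot Q$ are
$$\cB_1(Q)=Q\ot\mathbb B(L^2(Q))\qquad\text{and}\qquad\cB_2(Q)=\mathbb B(L^2(Q))\ot Q .$$

\begin{lemma}\label{split}
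Let $A\subset pPp$ and $B_1,B_2\subset P$. There are projections $z_0,z_1,z_2\in A'\cap pPp$ with sum $p$ such that:
\begin{enumerate}
\item either $z_0=0$, or $Az_0\nprec_PB_1$ and $Az_0\nprec_PB_2$;
\item for $j=1,2$, the functional $\tau(z_j\,\cdot)$ on $P$ extends to an $A$-central positive functional on $\langle P,e_{B_j}\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $Aq\prec_PB_j$ for a projection $q\in A'\cap pPp$, and let $f\le q$ be as above. The functional $\Tr(f\,\cdot)$ is normal and $A$-central. So its restriction to $P$ is $\tau(d\,\cdot)$, with $0\ne d\in L^1(A'\cap qPq)_+$. Choose $\lambda>0$ with $z=1_{[\lambda,\infty)}(d)\neq0$, and put $b=zd^{-1/2}$. Then $z\le q$, and $T\mapsto\Tr(fbTb)$ is an $A$-central positive extension of $\tau(z\,\cdot)$. Now take a maximal orthogonal family of non-zero projections in $A'\cap pPp$, each having such an extension for $j=1$ or $j=2$, and add the functionals of each kind.
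\end{proof}

\subsection{Property (T) and almost multiplicative maps}
Fix an infinite hyperbolic group $H$ with property (T) and a finite generating set $S$. Fix $\kappa>0$ such that, in every unitary representation of $H$, each vector $\xi$ is within $\kappa\max_{s\in S}\|s\xi-\xi\|$ of an invariant vector. An \emph{$H$-factor} is a II$_1$ factor $N$ generated by a representation $\rho:H\to\sU(N)$. We call $y=(\rho(s))_{s\in S}$ its \emph{Kazhdan tuple}. For every extension $P\supset N$ we have
\begin{equation}\label{gap}
\|b-E_{N'\cap P}(b)\|_2\le\kappa\max_{u\in y}\|[u,b]\|_2\qquad(b\in P).
\end{equation}

\begin{theorem}[{\cite[Theorem A]{CDI23}}]\label{universal}
Every separable tracial von Neumann algebra embeds into an $H$-factor.
\end{theorem}

The next lemma combines Christensen's perturbation argument \cite{Ch79} with the separability argument of \cite{Po86}. For a tracial von Neumann algebra $L$, we give $\mathbb M_3\otimes L\subset\mathbb B(\ell^2)\ot L$ the non-normalized trace $\Tr$. We identify $L$ with the corner of the projection $e=e_{11}\otimes1$, which has trace one.

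\begin{lemma}\label{perturb}
Let $N$ be an $H$-factor and $L$ a II$_1$ factor. There is a countable set $\Pi$ of normal, not necessarily unital, $*$-homomorphisms $N\to\mathbb M_3\otimes L$ with the following property. If $0<\eps\le1/10$ and $\Phi:N\to L$ is a Markov map with $\|\Phi(u)\|_2^2\ge1-\eps^2$ for all $u\in\sU(N)$, then some $\pi\in\Pi$ satisfies
$$\|\pi(x)-\Phi(x)\|_2\le7\eps\|x\|\qquad(x\in N).$$
\end{lemma}

\begin{proof}
Dilate $\Phi$ to a normal $*$-homomorphism $\rho:N\to\mathbb B(\ell^2)\ot L$ with $e\rho(x)e=\Phi(x)$. For $u\in\sU(N)$,
$$\|\rho(u)e\rho(u)^*-e\|_2^2=2-2\|\Phi(u)\|_2^2\le2\eps^2 .$$
Let $a$ be the element of least $2$-norm in the closed convex hull of the projections $\rho(u)e\rho(u)^*$. It commutes with $\rho(N)$, and $\|a-e\|_2\le\sqrt2\eps$. The projection $f=1_{[1/2,1]}(a)$ is a projection nearest to $a$, so $\|f-e\|_2\le3\eps$ and $\Tr(f)\le2$. As $L$ is a factor, there is a partial isometry $v$ with $v^*v=e\vee f$, $ve=e$ and $vv^*\in\mathbb M_3\otimes L$. The homomorphism $\pi(x)=v\rho(x)fv^*$ satisfies $\|\pi(x)-\Phi(x)\|_2\le6\eps\|x\|$.

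It remains to show that the normal homomorphisms $N\to\mathbb M_3\otimes L$ form a separable space for the metric $\sup_{\|x\|\le1}\|\pi(x)-\pi'(x)\|_2$. Suppose that $\pi$ and $\pi'$ are $\delta$-close in $2$-norm at $1$ and on the Kazhdan tuple $y$. The vector $\xi=\pi(1)\pi'(1)$ satisfies $\|\pi(u)\xi-\xi\pi'(u)\|_2\le\delta$ for $u\in y$. So it is within $\kappa\delta$ of a vector intertwining $\pi$ and $\pi'$. Hence $\|\pi(x)-\pi'(x)\|_2\le(2\kappa+2)\delta\|x\|$ for all $x$, and separability follows from that of $L^2(\mathbb M_3\otimes L)$.
\end{proof}

\subsection{Existentially closed and infinitely generic factors}
A II$_1$ factor $M$ is \emph{existentially closed} if every extension of $M$ embeds into an ultrapower of $M$ by a trace preserving map which is the diagonal embedding on $M$. We use this in the following form.
\begin{itemize}
\item[(E)] For every finite tuple $b$ in an extension of $M$, there are tuples $b^{(k)}$ in $M$ such that $(a,b^{(k)})\to(a,b)$ in $*$-distribution, for every finite tuple $a$ in $M$. The entries of $b^{(k)}$ can be chosen with the same norm bounds as those of $b$, and unitary where those of $b$ are unitary.
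\end{itemize}
The \emph{infinitely generic} factors form the largest class of separable II$_1$ factors which is embedding universal and in which every embedding is elementary. We need the following facts from \cite[Section 5]{FGHS16}; see also \cite[Section 6]{CDI22}.

\begin{theorem}\label{infgen}
Every infinitely generic factor is existentially closed. Every separable tracial von Neumann algebra embeds into an infinitely generic factor, and the class is closed under inductive limits of sequences. If $M\subset\widetilde M$ are both infinitely generic, then for some $\omega$ there is an isomorphism $M^\omega\cong\widetilde M^\omega$ which is the identity on $M$.
\end{theorem}

The last statement is the Keisler--Shelah theorem \cite[Theorem 5.7]{BBHU08}, applied with constants for the elements of $M$. Taking a further ultrapower makes the ultrafilter countably incomplete. Under the Continuum Hypothesis any free ultrafilter on $\mathbb N$ will do, but we do not assume it.

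\section{An Obstruction to Embeddings into Tensor Products}\label{obstruction}

Let $P=P_1\ot P_2$. The \emph{rank} of $d\in P_1\odot P_2$ is the least number of elementary tensors with sum $d$. It is submultiplicative and invariant under adjoints. For $x\in P$, let
$$h(x)=\sup\{|\langle x,\xi\otimes\eta\rangle| : \xi\in L^2(P_1),\ \eta\in L^2(P_2),\ \|\xi\|_2=\|\eta\|_2=1\}$$
be the largest Schmidt coefficient of $x$. It does not change when $P_1$ and $P_2$ are enlarged. The Schmidt decomposition of $d$ gives
\begin{equation}\label{rank}
|\langle d,x\rangle|\le h(x)\,\operatorname{rank}(d)^{1/2}\,\|d\|_2 .
\end{equation}
For unital subfactors the next lemma is contained in \cite[Lemma 3.1]{Ma26b}. We give a different proof, which covers the non-unital case that we need.

\begin{lemma}\label{height}
Let $0\neq A\subset pPp$ satisfy $A\nprec_PP_1$ and $A\nprec_PP_2$. Then $\inf_{u\in\sU(A)}h(u)=0$.
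\end{lemma}

\begin{proof}
Let $\sigma$ be the automorphism of $P\ot P$ which exchanges the two copies of $P_2$. If $x\in P$ has Schmidt coefficients $(s_k)$, then
$$\langle\sigma(x\otimes x),x\otimes x\rangle=\sum_ks_k^4\ge h(x)^4 .$$
Assume that $h\ge c>0$ on $\sU(A)$. Let $w$ be the element of least $2$-norm in the closed convex hull of $\{(u\otimes u)^*\sigma(u\otimes u):u\in\sU(A)\}$. Then $\tau(w)\ge c^4$, $w=(p\otimes p)w\sigma(p\otimes p)$, and $(u\otimes u)w=w\sigma(u\otimes u)$ for all $u\in\sU(A)$. Differentiating along one-parameter groups of $\sU(A)$ and using linearity, we obtain
\begin{equation}\label{leibniz}
(x\otimes1)w+(1\otimes x)w=w\sigma(x\otimes1)+w\sigma(1\otimes x)\qquad(x\in A).
\end{equation}

Choose $u_n\in\sU(A)$ with $\|E_{P_j}(au_nb)\|_2\to0$ for all $a,b\in P$ and $j=1,2$. Approximating $w$ by elements of $P\odot P$ shows that
\begin{equation}\label{mixing}
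\|E_{P_j\ot P}(w^*(u_n\otimes1)w)\|_2\to0\qquad(j=1,2).
\end{equation}
Put $x=u_n$ in \eqref{leibniz} and take the inner product with $(u_n\otimes1)w$. The first term gives $\|w\|_2^2$. The second gives $\tau(w^*(u_n^*\otimes u_n)w)$, which tends to $0$ because $u_n\to0$ weakly. The last two tend to $0$ by \eqref{mixing}, because $\sigma(u_n\otimes1)\in P_1\ot P$ and $\sigma(1\otimes u_n)\in P_2\ot P$. Thus $w=0$, a contradiction.
\end{proof}

The second ingredient is a variant of the trick of Higman, Neumann and Neumann \cite{HNN49}.

\begin{lemma}\label{words}
Let $(g_k)$ be a sequence of freely independent Haar unitaries in $Q$, and let $(x_k)$ be any sequence in $\sU(Q)$. Some extension of $Q$ contains unitaries $a,b,c$ with $x_k=ag_kbg_k^*c$ for all $k$.
\end{lemma}

\begin{proof}
Let $(f_k)$ be the canonical generators of $L(\mathbb F_\infty)$. In $Q*L(\mathbb F_\infty)$, both $(x_kf_k)$ and $(f_k)$ are sequences of freely independent Haar unitaries. Two HNN extensions give unitaries $v_1,v_2$ with $v_1g_kv_1^*=x_kf_k$ and $v_2g_kv_2^*=f_k$ for all $k$. Take $a=v_1$, $b=v_1^*v_2$ and $c=v_2^*$.
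\end{proof}

Under an embedding into a tensor product, the relation $x_k=ag_kbg_k^*c$ bounds the approximate rank of $x_k$ in terms of that of $g_k$. Lemma \ref{height} lets us choose $x_k$ so that this bound fails. The following proposition makes this precise, with constants that do not depend on $N$ or $Q$.

\begin{proposition}\label{kill}
Let $N\subset Q$ be II$_1$ factors, where $N$ is an $H$-factor containing $L(\mathbb F_\infty)$. There is an extension $Q^+\supset Q$ with the following property.

Let $P\supset Q$ be an extension, $\Theta:Q^+\to P\ot P$ a Markov map, and $\Phi=E_{Q\ot Q}\circ\Theta|_N$. Assume that, for some $0<\eps\le1/10$,
\begin{equation}\label{hyp}
\inf_{u\in\sU(Q^+)}\|\Theta(u)\|_2^2\ge1-\eps^2\qquad\text{and}\qquad\inf_{u\in\sU(N)}\|\Phi(u)\|_2^2\ge1-\eps^2 .
\end{equation}
Then there are positive functionals $\varphi_j$ on $\cB_j(Q)$, $j=1,2$, such that:
\begin{enumerate}
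\item $\varphi_1+\varphi_2\le\tau$ on $Q\ot Q$, and $\varphi_1(1)+\varphi_2(1)\ge1-38\eps$;
\item $|\varphi_j([\Phi(x),T])|\le14\eps\|x\|\|T\|$ for all $x\in N$ and $T\in\cB_j(Q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Pi$ be given by Lemma \ref{perturb} for $L=Q\ot Q$. Write $\mathbb M_3\otimes L=P_1\ot P_2$, where $P_1=\mathbb M_3\otimes Q$ and $P_2=Q$. We compute ranks and $h$ for this decomposition, using the trace $\Tr$. Let $(g_k)$ be the generators of $L(\mathbb F_\infty)\subset N$.

For each $\pi\in\Pi$ we make the following choices. Let $\pi(1)=z_0+z_1+z_2$ be given by Lemma \ref{split} for $\pi(N)$, $P_1$ and $P_2$. By Kaplansky's theorem, choose contractions $g_k'\in P_1\odot P_2$ with $\|\pi(g_k)-g_k'\|_2\le1/k$. Let $r_k\geq 1$ bound the rank of $g_k'$. By Lemma \ref{height}, or trivially if $z_0=0$, choose $x_k\in\sU(N)$ with
\begin{equation}\label{small}
h(\pi(x_k)z_0)\le\frac1{kr_k}.
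\end{equation}
Apply Lemma \ref{words} successively to the countably many sequences $(x_k)$ obtained in this way, and let $Q^+$ be the inductive limit.

Now let $\Theta$ satisfy \eqref{hyp}. Choose $\pi\in\Pi$ with $\|\pi(x)-\Phi(x)\|_2\le7\eps\|x\|$ for $x\in N$. We use the objects chosen for this $\pi$, and unitaries $a,b,c\in Q^+$ with $x_k=ag_kbg_k^*c$. For $u\in\sU(N)$ we have $\|\Theta(u)-\Phi(u)\|_2^2=\|\Theta(u)\|_2^2-\|\Phi(u)\|_2^2\le\eps^2$. Hence
\begin{equation}\label{eight}
\|\Theta(u)-\pi(u)\|_2\le8\eps\qquad(u\in\sU(N)).
\end{equation}
Four applications of \eqref{mult} give
$$\|\Theta(x_k)-\Theta(a)\Theta(g_k)\Theta(b)\Theta(g_k)^*\Theta(c)\|_2\le4\eps .$$
Choose contractions $a',b',c'\in P\odot P$ within $\eps$ of $\Theta(a),\Theta(b),\Theta(c)$ in $2$-norm, and let $r$ bound their ranks. The contraction
$$d_k=a'g_k'b'(g_k')^*c'\in(\mathbb M_3\otimes P)\odot P$$
has rank at most $r^3r_k^2$. By \eqref{eight},
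$$\|\pi(x_k)-d_k\|_2\le8\eps+4\eps+3\eps+2(8\eps+1/k)=31\eps+2/k .$$
Since $\|d_k\|_2\le\sqrt3$, the inequalities \eqref{rank} and \eqref{small} yield
$$\|z_0\|_2^2=\langle\pi(x_k),\pi(x_k)z_0\rangle\le(31\eps+2/k)\|z_0\|_2+\frac{\sqrt{3r^3}}{k}.$$
The number $r$ does not depend on $k$. Letting $k\to\infty$, we get $\|z_0\|_2\le31\eps$.

The basic construction of $P_j\subset P_1\ot P_2$ contains $\mathbb M_3\otimes\cB_j(Q)$. So Lemma \ref{split} provides $\pi(N)$-central positive functionals $\psi_j$ on $\mathbb M_3\otimes\cB_j(Q)$ which extend $\Tr(z_j\,\cdot)$. Let $\varphi_j$ be the restriction of $\psi_j$ to the corner $\cB_j(Q)$. Then $\varphi_1+\varphi_2\le\tau$ on $L$, and
$$\varphi_1(1)+\varphi_2(1)=\Tr((\pi(1)-z_0)e)\ge1-7\eps-31\eps .$$
This proves (1). For $d\in\mathbb M_3\otimes L$ and $T\in\cB_j(Q)$, the Cauchy--Schwarz inequality bounds both $|\psi_j(dT)|$ and $|\psi_j(Td)|$ by $\|d\|_2\|T\|$. Taking $d=\Phi(x)-\pi(x)$ proves (2).
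\end{proof}

\section{Embeddings of Infinitely Generic Factors into Their Tensor Squares}\label{generic}

We begin with two lemmas about bicommutants in ultrapowers of existentially closed factors. The first uses operator-valued semicircular elements in the manner of \cite{IT23}.

\begin{lemma}\label{isometric}
Let $M$ be existentially closed, let $\Psi_i:M\to P_i$ be Markov maps, and let $\Psi:M^\omega\to\prod_\omega P_i$ be their ultraproduct. Let $Y\subset\sU(M^\omega)$ be finite. If $\|\Psi(u)\|_2=1$ for all $u\in Y$, then $\|\Psi(v)\|_2=1$ for all $v\in\sU(Y^{cc})$.
\end{lemma}

\begin{proof}
The Markov map $\Psi_i^*\Psi_i$ is symmetric with respect to $\tau$. By \cite{Sh99}, some tracial extension of $M$ contains a self-adjoint element $s_i$ with $\|s_i\|\le2$ and $E_M(s_ixs_i)=\Psi_i^*\Psi_i(x)$ for $x\in M$. Thus
$$\|[u,s_i]\|_2^2=2-2\|\Psi_i(u)\|_2^2\qquad(u\in\sU(M)).$$
Fix $v\in\sU(Y^{cc})$ and represent the elements of $Y\cup\{v\}$ by families of unitaries. Applying (E) at each index, we find $s\in M^\omega$ with $\|[u,s]\|_2^2=2-2\|\Psi(u)\|_2^2$ for all $u\in Y\cup\{v\}$. Then $s\in Y^c$. So $s$ commutes with $v$, and $\|\Psi(v)\|_2=1$.
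\end{proof}

The second lemma encodes an embedding $M\to M\ot M$ inside $M^\omega$. The order of the choices matters: $Y^\sharp$ depends only on $Y$, while $t$ and $w$ are chosen last.

\begin{lemma}\label{code}
Let $M$ be existentially closed and $\theta:M\to M\ot M$ a unital $*$-homomorphism. To every finite tuple $Y$ in $\sU(M^\omega)$ one can assign a finite tuple $Y^\sharp$ in $\sU(M^\omega)$ so that the following holds. For all finite tuples $Y_1,Y_2,Z$ in $\sU(M^\omega)$, there are $t,w\in\sU(M^\omega)$ such that:
\begin{enumerate}
\item $tZt^*\subset Z^c$;
\item $wY_jw^*\subset(Y_j^\sharp\cup tY_j^\sharp t^*)^{cc}$ for $j=1,2$;
\item $\|wxw^*-\sum_ka_ktb_kt^*\|_2=\|\theta(x)-\sum_ka_k\otimes b_k\|_2$ for all $x\in M$ and all finite families $a_k,b_k\in M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a contraction $x$ and a finite tuple $y$ of unitaries in a tracial von Neumann algebra, put
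$$\gamma(x\mid y)=\sup_b\Big(\|[x,b]\|_2-4\kappa\max_{u\in y}\|[u,b]\|_2\Big),$$
where $b$ ranges over the contractions in all extensions of $W^*(x,y)$. This number depends only on the $*$-distribution of $(x,y)$. It is upper semicontinuous: if $(x_k,y_k)\to(x,y)$ in $*$-distribution, then an ultraproduct of almost optimal elements $b_k$ shows that $\limsup_k\gamma(x_k\mid y_k)\le\gamma(x\mid y)$.

By Theorem \ref{universal}, there is an $H$-factor $N\supset M$. Let $z$ be its Kazhdan tuple. In any extension $P$ of $N\ot N$, the expectations onto $(N\ot1)'\cap P$ and $(1\ot N)'\cap P$ commute. So \eqref{gap} gives
$$\|b-E_{(N\ot N)'\cap P}(b)\|_2\le2\kappa\max_{u\in(z\otimes1,\,1\otimes z)}\|[u,b]\|_2\qquad(b\in P).$$
Hence $\gamma(X\mid z\otimes1,1\otimes z)=0$ for every contraction $X\in N\ot N$. Let $z^{(k)}$ be tuples of unitaries in $M$ which approximate $z$ as in (E). Then
$$(X,z^{(k)}\otimes1,1\otimes z^{(k)})\to(X,z\otimes1,1\otimes z)$$
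in $*$-distribution for $X\in M\odot M$, and so, by Kaplansky's theorem, for all $X\in M\ot M$. Therefore $\gamma(\theta(u)\mid z^{(k)}\otimes1,1\otimes z^{(k)})\to0$ for every $u\in\sU(M)$.

Given $Y$, fix a representative $(Y(i))_{i\in I}$ consisting of tuples of unitaries. Define $Y^\sharp=(Y^\sharp(i))_i$ by taking $Y^\sharp(i)=z^{(k)}$, with $k$ so large that
\begin{equation}\label{sharp}
\gamma\big(\theta(u)\mid Y^\sharp(i)\otimes1,\,1\otimes Y^\sharp(i)\big)<\eps_i\qquad(u\in Y(i)).
\end{equation}

Now let $Y_1,Y_2$ and $Z=(Z(i))_i$ be given. Identify $M$ with $M\ot1$. Some extension of $M\ot M$ contains unitaries $T,W$ with $TxT^*=1\otimes x$ and $WxW^*=\theta(x)$ for $x\in M$. Fix a $\|\cdot\|_2$-dense sequence $(c_n)$ in the unit ball of $M$. By (E), \eqref{sharp} and upper semicontinuity, for each $i$ there are $t_i,w_i\in\sU(M)$ such that:
\begin{itemize}
\item $\|[t_iut_i^*,v]\|_2<\eps_i$ for all $u,v\in Z(i)$;
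\item $\gamma\big(w_iuw_i^*\mid Y_j^\sharp(i),\,t_iY_j^\sharp(i)t_i^*\big)<\eps_i$ for all $u\in Y_j(i)$ and $j=1,2$;
\item the $*$-moments of degree at most $1/\eps_i$ of $(t_i,w_i,(c_n)_{n\le1/\eps_i})$ are within $\eps_i$ of those of $(T,W,(c_n)_{n\le1/\eps_i})$.
\end{itemize}
Put $t=(t_i)$ and $w=(w_i)$. The first two conditions give (1) and (2). The third shows that $(t,w,a)$ and $(T,W,a)$ have the same $*$-distribution for every finite tuple $a$ in $M$, which gives (3).
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}\label{main}
Let $M$ be an infinitely generic II$_1$ factor and $\theta:M\to M\ot M$ a unital $*$-homomorphism. There is a projection $p\in\theta(M)'\cap(M\ot M)$ such that $\theta(M)p$ is amenable relative to $M\ot1$ and $\theta(M)(1-p)$ is amenable relative to $1\ot M$.
\end{theorem}

\begin{proof}
Using Theorems \ref{universal} and \ref{infgen}, construct a chain
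$$M*L(\mathbb F_\infty)\subset N_1\subset N_1^+\subset G_1\subset N_2\subset N_2^+\subset G_2\subset\cdots .$$
Here $N_n$ is an $H$-factor with Kazhdan tuple $y_n$, the extension $N_n^+$ is given by Proposition \ref{kill} for the inclusion $N_1\subset N_n$, and $G_n$ is infinitely generic. This is the interlacing construction of \cite{CDI23,CDI22}, with the extensions $N_n^+$ inserted. The inductive limit $\widetilde M$ is infinitely generic. By Theorem \ref{infgen}, we may identify $M^\omega$ with $\widetilde M^\omega$ by an isomorphism which is the identity on $M$.

For a function $m:I\to\mathbb N$, put
$$\cN_m=\prod_\omega N_{m(i)}\subset\widetilde M^\omega\qquad\text{and}\qquad y_m=(y_{m(i)})_i .$$
Since $\bigcup_nN_n$ is dense in $\widetilde M$ and $\omega$ is countably incomplete, every finite subset of $\widetilde M^\omega$ lies in some $\cN_m$. Since the constant in \eqref{gap} is the same for all $N_n$, we have
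\begin{equation}\label{commutants}
y_m^c=\prod_\omega(N_{m(i)}'\cap\widetilde M)\qquad\text{and}\qquad\cN_m\subset y_m^{cc}.
\end{equation}

Let $Y\mapsto Y^\sharp$ be the assignment of Lemma \ref{code}. We make the following choices, in order.
\begin{itemize}
\item Put $Y_1=y_1$, and choose a function $m$ with $Y_1^\sharp\subset\cN_m$.
\item Put $Y_2=y_{m+1}$, and choose a function $\ell\ge m$ with $Y_2^\sharp\subset\cN_\ell$.
\item Put $Z=y_\ell$, and let $t,w$ be given by Lemma \ref{code}.
\end{itemize}
From now on, $(t_i)$ and $(w_i)$ denote representatives of $t$ and $w$ by unitaries of $\widetilde M$. By \eqref{commutants} and Lemma \ref{code}(2),
\begin{equation}\label{inclusions}
w\cN_1w^*\subset(Y_1^\sharp\cup tY_1^\sharp t^*)^{cc}\qquad\text{and}\qquad w\cN_{m+1}w^*\subset(Y_2^\sharp\cup tY_2^\sharp t^*)^{cc}.
\end{equation}

Put $C_i=N_{\ell(i)}'\cap\widetilde M$. Since $N_{\ell(i)}$ is a factor, $N_{\ell(i)}\vee C_i$ is canonically isomorphic to $N_{\ell(i)}\ot C_i$. Define a Markov map $\Psi_i:\widetilde M\to\widetilde M\ot\widetilde M$ as the expectation onto $N_{\ell(i)}\vee C_i$, followed by the trace preserving homomorphism
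$$ab\mapsto a\otimes t_i^*bt_i\qquad(a\in N_{\ell(i)},\ b\in C_i).$$
By Lemma \ref{code}(1) and \eqref{commutants}, we have $t\cN_\ell t^*\subset(tZt^*)^{cc}\subset Z^c=\prod_\omega C_i$. So the ultraproduct $\Psi$ of the maps $\Psi_i$ satisfies
\begin{equation}\label{decode}
\Psi(a\,tbt^*)=(a_i\otimes b_i)_i\qquad\text{for all }a=(a_i),\ b=(b_i)\in\cN_\ell .
\end{equation}
Finally, put $\Theta_i=\Psi_i\circ\Ad(w_i)$ and $\Phi_i=E_i\circ\Theta_i$, where $E_i$ is the expectation onto $N_{m(i)}\ot N_{m(i)}$.

\begin{claim}\label{approx}
The following hold:
\begin{enumerate}
\item $\lim_\omega\inf\{\|\Theta_i(u)\|_2:u\in\sU(N_{m(i)+1})\}=1$;
\item $\lim_\omega\inf\{\|\Phi_i(u)\|_2:u\in\sU(N_1)\}=1$;
\item $\lim_\omega\|\Phi_i(x)-\theta(x)\|_2=0$ for every $x\in M$.
\end{enumerate}
\end{claim}

\noindent\emph{Proof of the claim.}
By \eqref{decode}, $\Psi$ sends the elements of $Y_2^\sharp\cup tY_2^\sharp t^*$ to unitaries. Lemma \ref{isometric}, applied to $\widetilde M$, and \eqref{inclusions} give $\|\Psi(wuw^*)\|_2=1$ for every $u\in\sU(\cN_{m+1})$. Taking $u=(u_i)$, where $u_i$ attains the infimum up to $\eps_i$, proves (1).

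Since $Y_1^\sharp\subset\cN_m$, formula \eqref{decode} also shows that the ultraproduct of the maps $E_i\circ\Psi_i$ sends the elements of $Y_1^\sharp\cup tY_1^\sharp t^*$ to unitaries. The same argument now proves (2).

For (3), let $\xi=\sum_ka_k\otimes b_k\in M\odot M$. As $M\subset\cN_\ell$, we have $\Psi(\sum_ka_ktb_kt^*)=\xi$. By Lemma \ref{code}(3), $\|\Psi(wxw^*)-\xi\|_2\le\|\theta(x)-\xi\|_2$. Letting $\xi\to\theta(x)$, we get $\lim_\omega\|\Theta_i(x)-\theta(x)\|_2=0$. Since $E_i$ fixes $\theta(x)$, (3) follows.\hfill$\blacksquare$

\medskip
Recall that $N_{m(i)}^+\subset N_{m(i)+1}$. By (1) and (2) of the claim, the restriction of $\Theta_i$ to $N_{m(i)}^+$ satisfies \eqref{hyp} with $N=N_1$, $Q=N_{m(i)}$, $P=\widetilde M$ and $\eps=\delta_i$, for some $\delta_i>0$ with $\lim_\omega\delta_i=0$. For $\omega$-almost every $i$, Proposition \ref{kill} thus provides functionals $\varphi_{j,i}$ on $\cB_j(N_{m(i)})$.

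We pull these back to $\cB_j(M)$. Choose a left $M$-linear isometry $V_i:L^2(N_{m(i)})\to L^2(M)\otimes\ell^2$. Tensor the normal map $T\mapsto V_i^*(T\otimes1)V_i$ with the inclusion $M\subset N_{m(i)}$. This gives unital completely positive maps $\Lambda_{j,i}:\cB_j(M)\to\cB_j(N_{m(i)})$. They are the identity on $M\ot M$, hence $M\ot M$-bimodular. Put
$$\varphi_j=\lim_\omega\varphi_{j,i}\circ\Lambda_{j,i}.$$
By Proposition \ref{kill}(1), $\varphi_1+\varphi_2=\tau$ on $M\ot M$. For $x\in M$ and $T\in\cB_j(M)$, Proposition \ref{kill} and the Cauchy--Schwarz inequality give
$$|\varphi_{j,i}([\theta(x),\Lambda_{j,i}(T)])|\le\big(14\delta_i\|x\|+2\|\theta(x)-\Phi_i(x)\|_2\big)\|T\| .$$
So $\varphi_j$ is $\theta(M)$-central, by Claim \ref{approx}(3).

On $M\ot M$ write $\varphi_j=\tau(a_j\,\cdot)$. The positive elements $a_1,a_2$ commute with $\theta(M)$, and $a_1+a_2=1$. Let $p=1_{[1/2,1]}(a_1)$, $b_1=pa_1^{-1/2}$ and $b_2=(1-p)a_2^{-1/2}$. The functionals $T\mapsto\varphi_j(b_jTb_j)$ are $\theta(M)$-central, and they restrict to $\tau(p\,\cdot)$ and $\tau((1-p)\,\cdot)$ on $M\ot M$. This proves the theorem.
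\end{proof}

Relative amenability cannot be replaced by intertwining in Theorem \ref{main}. Indeed, the image of the embedding $M\cong M\ot R\subset M\ot M$ intertwines into neither leg.

\section{Indecomposability Results}\label{results}

\subsection{Arbitrary existentially closed factors}
We first prove \cite[Conjecture 7.5]{CDI22}. The argument adapts the proof of \cite[Theorem 7.6]{CDI22}, with a hypertrace in place of almost invariant vectors in $\ell^2(\Gamma)$.

\begin{theorem}\label{nofull}
If $M$ is existentially closed and $M=A\ot B$ for II$_1$ factors $A$ and $B$, then $B$ is not full.
\end{theorem}

\begin{proof}
Assume that $B$ is full. By Connes' spectral gap theorem \cite{Co76}, there are $b_1,\dots,b_n\in\sU(B)$ and $C>0$ such that
$$\|x-E_A(x)\|_2\le C\sum_j\|[x,b_j]\|_2\qquad(x\in M).$$
In an extension of $M\ot M$ there is a unitary conjugating $M\ot1$ onto $1\ot M$. So (E) gives $v_k\in\sU(M)$ with $\|[v_k^*xv_k,b_j]\|_2\to0$ for all $x\in M$ and all $j$.

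Fix $b\in B$ and put $a_k=E_A(v_k^*bv_k)$. Then $\|bv_k-v_ka_k\|_2\to0$ and $\|b^*v_k-v_ka_k^*\|_2\to0$. Every $T\in1\otimes\mathbb B(L^2(B))$ commutes with the right action of $A$ on $L^2(M)$. Hence
$$\langle Tbv_k,v_k\rangle=\langle Tv_k,v_ka_k^*\rangle+o(1)=\langle bTv_k,v_k\rangle+o(1).$$
Any limit point of the states $\langle\,\cdot\,v_k,v_k\rangle$ is therefore $B$-central. So $B\cong R$, which is not full. This is a contradiction.
\end{proof}

By \cite[Theorem 7.7]{CDI22}, $A$ and $B$ cannot both contain $L(\mathbb F_2)$. The next result needs a free group factor on one side only.

\begin{theorem}\label{free}
Let $M=A\ot B$ be existentially closed, where $A$ and $B$ are II$_1$ factors. If $A$ contains $L(\mathbb F_2)$, then $B\cong R$.
\end{theorem}

\begin{proof}
Assume that $B$ is not amenable. By \cite{Co76}, there are $u_1,\dots,u_n\in\sU(B)$ with $\|\sum_ku_k\otimes\overline{u_k}\|_{\min}<n$. Replacing them by all their products of a fixed large length, we may assume that this norm is at most $n/8$ and that $n\ge3$. Let $\pi:\mathbb F_n\to\sU(B)$ send the free generators to $u_1,\dots,u_n$. Let $\Sigma$ consist of the generators and their inverses. Expanding the $k$-th power gives
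$$\sum_{|g|=k}|\tau(\pi(g))|^2\le(\tau\otimes\overline\tau)\Big(\Big(\sum_{s\in\Sigma}\pi(s)\otimes\overline{\pi(s)}\Big)^k\Big)\le(n/4)^k .$$

Put $r=\sqrt{2/n}$. By \cite{Ha79}, there is a unitary representation $\rho$ of $\mathbb F_n$ with a vector $\xi$ such that $\langle\rho(g)\xi,\xi\rangle=r^{|g|}$. Consider $\rho\otimes\pi$ on $\mathcal H_\rho\otimes L^2(B)$. Its coefficient at $\zeta=\xi\otimes1$ is $r^{|g|}\tau(\pi(g))$, which is square summable by the estimate above. By Godement's theorem \cite[13.8.6]{Di77}, the subrepresentation generated by $\zeta$ is contained in the regular representation. The same holds for its translates under the right action of $\sU(B)$. The closed span $\mathcal H$ of these translates is therefore an $L(\mathbb F_n)$-$B$-bimodule. On $\mathcal H$, the operator $D\eta=\sum_{s\in\Sigma}\lambda_s\eta\,\pi(s)^*$ has norm at least
$$\langle D\zeta,\zeta\rangle=2nr=\sqrt{8n}.$$

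Embed $L(\mathbb F_n)$ into $A$. Then $\mathcal H$ is contained in the $M$-bimodule $L^2(M)\otimes_{L(\mathbb F_n)}\mathcal H\otimes_BL^2(M)$. By \cite[Theorem A]{IT23}, every $M$-bimodule is weakly contained in $L^2(M)$. So $D$ has norm at least $\sqrt{8n}$ on $L^2(A)\otimes L^2(B)$. But by Fell's absorption principle and Kesten's formula, its norm there is $2\sqrt{2n-1}<\sqrt{8n}$.
\end{proof}

\subsection{Infinitely generic factors}
For these factors, Theorem \ref{main} removes all assumptions on the tensor factors.

\begin{theorem}\label{tensor}
Let $M$ be an infinitely generic II$_1$ factor.
\begin{enumerate}
\item If $A,B\subset M$ are commuting II$_1$ subfactors with $[M:A\vee B]<\infty$, then $A\cong R$ or $B\cong R$.
\item If $M=A\ot B$ for II$_1$ factors $A$ and $B$, then, up to order, $A\cong M$ and $B\cong R$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Put $d=[M:A\vee B]$. The basic construction of $A\vee B\subset M$ is isomorphic to $L=A^d\ot B$. Since $M$ is McDuff, $A^d$ embeds into $M^d\cong M$. We obtain an embedding $\theta:M\to L\subset M\ot M$ with $[L:\theta(M)]<\infty$. By Theorem \ref{main}, for some $j$ there is a non-zero $\theta(M)$-central positive functional $\varphi$ on $\cB_j(M)$.

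Let $m_1=1,m_2,\dots,m_n$ be a Pimsner--Popa basis of $L$ over $\theta(M)$ \cite{PP86}, and let $E:L\to\theta(M)$ be the expectation. The positive functional $\psi(T)=\sum_k\varphi(m_k^*Tm_k)$ is non-zero. For $x\in L$,
$$\psi(Tx)=\sum_{k,l}\varphi\big(m_k^*Tm_lE(m_l^*xm_k)\big)=\sum_{k,l}\varphi\big(E(m_l^*xm_k)m_k^*Tm_l\big)=\psi(xT).$$
If $j=1$, the restriction of $\psi$ to $1\otimes\mathbb B(L^2(M))$ is $B$-central, so $B\cong R$. If $j=2$, we get in the same way that $A^d\cong R$, so $A\cong R$.

(2) By (1), we may assume that $B\cong R$. The central sequence algebra of an infinitely generic factor is a factor \cite[Theorem 6.4]{CDI23}. As in \cite[Corollary 7.4]{CDI22}, we apply Marrakchi's result that factoriality of the central sequence algebra passes to tensor factors \cite[Theorem F]{Mar18}. So the central sequence algebra of $A$ is a factor. It is non-trivial by Theorem \ref{nofull}, hence non-abelian. McDuff's theorem \cite{McD70} gives $A\cong A\ot R\cong M$.
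\end{proof}

By \cite[Theorem 7.6]{CDI22}, if an existentially closed factor is a crossed product by $\Gamma$, then $\Gamma$ is inner amenable. For infinitely generic factors we can determine exactly which groups occur.

\begin{theorem}\label{crossed}
Let $M$ be an infinitely generic II$_1$ factor and $\Gamma$ a countable group. Then $M\cong Q\rtimes\Gamma$ for some trace preserving action on a tracial von Neumann algebra $Q$ if and only if $\Gamma$ is amenable. In particular, $M$ is neither a group factor nor a group measure space factor.
\end{theorem}

\begin{proof}
If $\Gamma$ is amenable, the Bernoulli crossed product $R^\Gamma\rtimes\Gamma$ is isomorphic to $R$. So $M\cong(M\ot R^\Gamma)\rtimes\Gamma$.

Conversely, let $M=Q\rtimes\Gamma$. Apply Theorem \ref{main} to the comultiplication $\theta(au_g)=au_g\otimes u_g$ of \cite{PV10}. We get a state on $\cB_1(M)$ or $\cB_2(M)$ which is invariant under all $\Ad(u_g\otimes u_g)$. Its restriction to the leg $\mathbb B(L^2(M))$ is invariant under all $\Ad(u_g)$. Restricting further to $\ell^\infty(\Gamma)$, which acts diagonally on $L^2(M)=\bigoplus_gu_gL^2(Q)$, gives an invariant mean on $\Gamma$.

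If $Q$ were abelian, $M$ would therefore be hyperfinite. But $R$ is not existentially closed, by \cite{FGHS16} and the negative solution of the Connes embedding problem \cite{JNVWY20}.
\end{proof}

\section{Open Problems and Final Comments}\label{open}

The proof of Theorem \ref{main} uses infinite genericity of $M$, beyond existential closedness, only through the isomorphism $M^\omega\cong\widetilde M^\omega$. We have not been able to avoid this step.

\begin{op}
Do Theorems \ref{main}, \ref{tensor} and \ref{crossed} hold for every existentially closed II$_1$ factor?
\end{op}

By the last paragraph of the proof of Theorem \ref{free}, a positive answer to the next question would show that no existentially closed factor is a tensor product of two non-amenable factors. That proof answers the question when one of the two factors contains $L(\mathbb F_2)$.

\begin{op}
Given non-amenable II$_1$ factors $A$ and $B$, is there an $A$-$B$-bimodule which is not weakly contained in $L^2(A)\otimes L^2(B)$?
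\end{op}

Finally, \cite[Conjecture 8.3]{CDI22} predicts that existentially closed factors have no Cartan subalgebras. For infinitely generic factors, Theorem \ref{crossed} excludes those that come from free group actions. A general Cartan subalgebra does not come with a comultiplication, so our method does not apply to it.

\begin{thebibliography}{JNVWY20}

\bibitem[AGKE22]{AGKE22} S. Atkinson, I. Goldbring and S. Kunnawalkam Elayavalli, \emph{Factorial relative commutants and the generalized Jung property for II$_1$ factors}, Adv. Math. 396 (2022).

\bibitem[BBHU08]{BBHU08} I. Ben Yaacov, A. Berenstein, C. W. Henson and A. Usvyatsov, \emph{Model theory for metric structures}, in London Math. Soc. Lecture Note Ser. 350, 2008.

\bibitem[CDI22]{CDI22} I. Chifan, D. Drimbe and A. Ioana, \emph{Tensor product indecomposability results for existentially closed factors}, arXiv:2208.00259.

\bibitem[CDI23]{CDI23} I. Chifan, D. Drimbe and A. Ioana, \emph{Embedding universality for II$_1$ factors with property (T)}, Adv. Math. 417 (2023).

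\bibitem[Ch79]{Ch79} E. Christensen, \emph{Subalgebras of a finite algebra}, Math. Ann. 243 (1979).

\bibitem[Co76]{Co76} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).

\bibitem[Di77]{Di77} J. Dixmier, \emph{C$^*$-algebras}, North-Holland, 1977.

\bibitem[FGHS16]{FGHS16} I. Farah, I. Goldbring, B. Hart and D. Sherman, \emph{Existentially closed II$_1$ factors}, Fund. Math. 233 (2016).

\bibitem[FIT26]{FIT26} A. Fern\'andez Quero, A. Ioana and H. Tan, \emph{A class of II$_1$ factors without non-trivial crossed product decompositions}, arXiv:2606.31929.

\bibitem[FV12]{FV12} P. Fima and S. Vaes, \emph{HNN extensions and unique group measure space decomposition of II$_1$ factors}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem[Ge98]{Ge98} L. Ge, \emph{Applications of free entropy to finite von Neumann algebras, II}, Ann. of Math. 147 (1998).

\bibitem[GHS13]{GHS13} I. Goldbring, B. Hart and T. Sinclair, \emph{The theory of tracial von Neumann algebras does not have a model companion}, J. Symbolic Logic 78 (2013).

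\bibitem[Ha79]{Ha79} U. Haagerup, \emph{An example of a non nuclear C$^*$-algebra which has the metric approximation property}, Invent. Math. 50 (1979).

\bibitem[HNN49]{HNN49} G. Higman, B. H. Neumann and H. Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. 24 (1949).

\bibitem[IT23]{IT23} A. Ioana and H. Tan, \emph{Existential closedness and the structure of bimodules of II$_1$ factors}, arXiv:2306.00474.

\bibitem[JNVWY20]{JNVWY20} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, \emph{MIP$^*$=RE}, arXiv:2001.04383.

\bibitem[Ma26a]{Ma26a} M. Ma, \emph{Embeddings of ultraproducts into group von Neumann algebras}, arXiv:2611.04926.

\bibitem[Ma26b]{Ma26b} M. Ma, \emph{Unique factorization theorems for free and tensor products of type II$_1$ factors without separable masas}, arXiv:2612.10979.

\bibitem[Mar18]{Mar18} A. Marrakchi, \emph{Stability of products of equivalence relations}, Compos. Math. 154 (2018).

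\bibitem[McD70]{McD70} D. McDuff, \emph{Central sequences and the hyperfinite factor}, Proc. London Math. Soc. 21 (1970).

\bibitem[Oz04]{Oz04} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. 192 (2004).

\bibitem[OP10]{OP10} N. Ozawa and S. Popa, \emph{On a class of II$_1$ factors with at most one Cartan subalgebra}, Ann. of Math. 172 (2010).

\bibitem[PP86]{PP86} M. Pimsner and S. Popa, \emph{Entropy and index for subfactors}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem[Po83]{Po83} S. Popa, \emph{Orthogonal pairs of $*$-subalgebras in finite von Neumann algebras}, J. Operator Theory 9 (1983).

\bibitem[Po86]{Po86} S. Popa, \emph{Correspondences}, INCREST preprint, 1986.

\bibitem[Po06]{Po06} S. Popa, \emph{Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups, I}, Invent. Math. 165 (2006).

\bibitem[PV10]{PV10} S. Popa and S. Vaes, \emph{Group measure space decomposition of II$_1$ factors and W$^*$-superrigidity}, Invent. Math. 182 (2010).

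\bibitem[Sh99]{Sh99} D. Shlyakhtenko, \emph{$A$-valued semicircular systems}, J. Funct. Anal. 166 (1999).

\bibitem[Su19]{Su19} W. Sucpikarnon, \emph{Classification of tensor decompositions for II$_1$ factors}, arXiv:1908.07440.

\bibitem[Ue05]{Ue05} Y. Ueda, \emph{HNN extensions of von Neumann algebras}, J. Funct. Anal. 225 (2005).

\end{thebibliography}

\end{document}
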